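\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\,\mathrm{d}}

\title[The Zakharov system on tori]{Global regularity and growth of solutions to the Zakharov system on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove global regularity, with a polynomial bound on the $H^2$ growth, for the Zakharov system on every rectangular torus of dimension 3 or 4. In dimension 3 the mass is assumed small. In dimension 4, which is energy-critical, the data may be anywhere below the ground state threshold.
\end{abstract}

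\maketitle

\section{Introduction}

\subsection{Growth of Sobolev norms for the Zakharov system}

Consider the Zakharov system \cite{Za}
\begin{equation}\label{Z}
(i\partial_t+\Delta)u=nu,\qquad(\partial_t^2-\Delta)n=\Delta|u|^2,
\end{equation}
with $u$ complex and $n$ real. Write $U=(u,n,n_t)$ and $\cH^k=H^k\times H^{k-1}\times H^{k-2}$. In dimension $d\leq4$, the conservation laws bound the $\cH^1$ norm of sufficiently small solutions, and $d=4$ is critical. Does such a bound keep a smooth solution smooth? If so, how fast can its higher norms grow?

On $\R^d$ the first question is well understood. Global regularity is due to Sulem and Sulem \cite{SS} for $d=1$, to Added and Added \cite{AA} for $d=2$, and to Bourgain and Colliander \cite{BC} for $d=3$; see \cite{CS} for polynomial bounds in the plane. For $d=4$, small data were treated in \cite{BGHN}. Data below the ground state were treated by Guo and Nakanishi \cite{GN} in the radial case, and by Candy, Herr and Nakanishi \cite{CHN} in general.

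On tori, well-posedness in $\cH^1$ is known for $d=1$ by Bourgain \cite{B} and for $d=2$ by Kishimoto \cite{Ki}. For $d\geq3$, the local theories of \cite{Ki,KNS} require more regularity of $n$ than the energy provides, so they cannot be iterated. As far as we know, global regularity on $\T^3$ and $\T^4$ has remained open, even for small data.

We answer both questions in these two dimensions, using an idea of Deng and Germain \cite{DG}. They estimated the increment of a modified energy for NLS by spacetime norms of the solution. They then gained over the iterated local bound by transferring the long-time Strichartz estimates of \cite{DGG} to the nonlinear flow. The same idea gave polynomial bounds for the energy-critical NLS with small energy on generic irrational tori, see Deng \cite{D} and Zhu \cite{Zh}. For \eqref{Z}, it turns out to work on all rectangular tori, rational ones included.

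\subsection{Main results}

Let $\T^d=\prod_{j=1}^d\R/\ell_j\mathbb{Z}$, with arbitrary $\ell_j>0$. Smooth data give rise to a smooth solution on a maximal interval $[0,T^*)$ (see Proposition \ref{local}). Let
\[
S=\|W^2\|_{L^2(\R^4)},\qquad W(x)=(1+|x|^2/8)^{-1}.
\]
This is the best constant in the inequality $S\|f\|_{L^4}^2\leq\|\nabla f\|_{L^2}^2$ on $\R^4$. We write $n_-=\max(-n,0)$.

\begin{thm}\label{main}
Let $U$ be a maximal smooth solution to \eqref{Z} on $\T^d$, with $\|U(0)\|_{\cH^2}=A$ and $\|U(t)\|_{\cH^1}\leq E$ on $[0,T^*)$. Assume one of the following.

(1) $d=3$.

(2) $d=4$, and there are $\varrho>0$ and $b<S$ such that $\|n_-(t)\|_{L^2(B(x,\varrho))}\leq b$ for all $x\in\T^4$ and $t\in[0,T^*)$.

Then $T^*=\infty$, and
\begin{equation}\label{growth}
\|U(t)\|_{\cH^2}\lesssim A+(1+t)^{150},
\end{equation}
with a constant depending only on $\ell$, $E$, $\varrho$ and $b$.
\end{thm}

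The hypotheses can be checked on the data. If $n_t(0)$ has mean zero, then \eqref{Z} conserves $\|u\|_{L^2}$ and
\[
\mathsf{E}[U]=\int_{\T^d}\Big(|\nabla u|^2+n|u|^2+\tfrac12n^2+\tfrac12\big||\nabla|^{-1}n_t\big|^2\Big)\dd x .
\]
Fix $c_*>0$ such that $S\|f\|_{L^4}^2\leq\|\nabla f\|_{L^2}^2+c_*\|f\|_{L^2}^2$ on $\T^4$ (see Section \ref{red}).

\begin{thm}\label{data}
Let $U(0)=(u_0,n_0,n_1)$ be smooth, with $\int n_1=0$. In each of the following cases, the solution is global, smooth, and satisfies \eqref{growth}.

(1) $d=3$, $\|U(0)\|_{\cH^1}\leq R$, and $\|u_0\|_{L^2}$ is small enough in terms of $R$ and $\ell$.

(2) $d=4$, $\|n_0\|_{L^2}<S$, and $\mathsf{E}[U(0)]+c_*\|u_0\|_{L^2}^2<S^2/2$.
\end{thm}

\begin{rem}
The threshold in (2) is that of \cite{GN,CHN}, with the mass correction used by Yue \cite{Y} for the focusing NLS on $\T^4$. By Theorem \ref{main}, a solution on $\T^4$ which blows up while remaining bounded in $\cH^1$ must satisfy
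\[
\limsup_{t\to T^*}\sup_x\|n_-(t)\|_{L^2(B(x,\varrho))}\geq S\quad\text{for every }\varrho>0 .
\]
On $\R^4$, Krieger and Schmid \cite{KS} constructed blow-up by concentration of $(W,-W^2)$. We do not prove that such solutions exist on the torus.
\end{rem}

\begin{rem}
The exponent $150$ has not been optimized. For the norms above $\cH^2$ we prove finiteness, but no polynomial bound. We do not address uniqueness for data which are only in $\cH^1$.
\end{rem}

\subsection{Idea of the proof}

Take $d=4$ and let $H=-\Delta+n(t)$. The modified energy
\begin{equation}\label{mod}
\cE=2\|Hu\|_{L^2}^2+\|n_t\|_{L^2}^2+\|\nabla n\|_{L^2}^2
\end{equation}
measures the square of the $\cH^2$ norm, and satisfies
\begin{equation}\label{identity}
\frac{\mathrm{d}\cE}{\mathrm{d}t}=4\int_{\T^4}n_t\big(|\nabla u|^2+n|u|^2\big)\dd x .
\end{equation}
Energies built on $Hu=iu_t$ are classical, see \cite{OT} and, for NLS, \cite{PTV}.

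Suppose $\|U\|_{\cH^2}\leq\Lambda$. On an interval $I$ of length $\Lambda^{-1}$, the potential $n$ is essentially static. As in \cite{BGT}, Schr\"odinger waves of frequency at most $\Lambda$ behave on $I$ as they would on $\R^4$. Below the threshold $S$ the potential cannot trap them, and we obtain $\|\nabla u\|_{L^2_tL^4_x(I)}\lesssim\Lambda^{0+}$. Thus $\cE$ changes by at most $\Lambda^{1+}$ on $I$. Iterating gives $\Lambda^{2+}$ per unit time, which is not enough to exclude blow-up.

As in \cite{DG}, we show that this local bound cannot be nearly attained on most intervals. The long-time dispersion now comes from the fact that some of the waves are slow. First, $n$ obeys the Strichartz estimates of the free wave equation up to time $\Lambda^{-1/2}$, so it is rarely concentrated at scale $\Lambda^{-1}$. Second, the part of $u$ at frequency $N\ll\Lambda$ obeys the endpoint Strichartz estimate up to time $N^{-2/3}\Lambda^{-1/3}$. Inserting these two facts in \eqref{identity}, we find an increment $\Lambda^{2-1/150}$ per unit time, whence \eqref{growth}.

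\subsection{Notations}

We write $\|\cdot\|_q$ for the $L^q$ norm in space. We use both $L^p_tL^q_x$ and $L^q_xL^p_t$. By Minkowski's inequality, $\|f\|_{L^q_xL^2_t}\leq\|f\|_{L^2_tL^q_x}$ for $q\geq2$, and the reverse inequality holds for $q\leq2$. The letters $M,N$ denote dyadic numbers, and $P_N$, $P_{\leq N}$, $P_{>N}$ are smooth Littlewood--Paley projections. The symbol of $P_N$ is supported in $N/2\leq|\xi|\leq2N$, except that on the torus $N\geq1$ and $P_1=P_{\leq1}$. An estimate involving the exponent $a+$ holds with $a+\varepsilon$ for every $\varepsilon>0$. Implicit constants may depend on $\ell,E,\varrho,b$ and $\varepsilon$.

\section{Preparations}

\subsection{Reduction to dimension four}\label{red}

A solution on $\T^3$ is also a solution on $\T^3\times(\R/\mathbb{Z})$, independent of $x_4$ and with the same norms. It satisfies $\|n\|_{L^2(B(x,\varrho))}\leq(2\varrho)^{1/2}E$. Hence part (1) of Theorem \ref{main} follows from part (2), and we take $d=4$ from now on.

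We may assume that balls of radius $\varrho$ in $\T^4$ are Euclidean. Fix finitely many smooth real functions $\chi_j$, each supported in such a ball $B_j$, with $\sum\chi_j^2=1$. Then
\begin{equation}\label{ims}
S\sum_j\|\chi_jf\|_4^2\leq\sum_j\|\nabla(\chi_jf)\|_2^2\leq\|\nabla f\|_2^2+C\|f\|_2^2 .
\end{equation}
Since $\|f\|_4^2\leq\sum\|\chi_jf\|_4^2$, this shows in particular that $c_*$ exists.

We call a smooth real function $n$ on $\T^4$ \emph{admissible} if $\|n\|_2\leq E$ and $\|n_-\|_{L^2(B(x,\varrho))}\leq b$ for all $x$. This class is convex and translation invariant, so it is preserved by the heat flow.

\subsection{Linear estimates}

Let $\cR(z)=(-\Delta-z)^{-1}$ be the free resolvent on $\R^4$.

\begin{prop}\label{linear}
Parts (1)--(3) below are set on $\R^4$, and parts (4), (5) on $\T^4$.

(1) On any time interval containing $t_0$,
\[
\|w\|_{L^2_tL^4_x}\lesssim\|w(t_0)\|_2+\|(i\partial_t+\Delta)w\|_{L^1_tL^2_x+L^2_tL^{4/3}_x}.
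\]

(2) For $z\notin[0,\infty)$, one has $\|\cR(z)\|_{L^{4/3}\to L^4}\lesssim1$ and $\|\cR(z)\|_{L^{10/7}\to L^{10/3}}\lesssim|z|^{-1/5}$.

(3) If $V\in L^2$ is real, $z>0$, and $f\in L^4$ solves $f=-\cR(z\pm i0)Vf$, then $f=0$.

(4) If $|J|\leq1$ and $t_0\in J$, then, with all norms taken over $J$,
\begin{multline*}
\|P_Mn\|_{L^{40/3}_tL^{20/9}_x}+M^{-1}\|P_Mn_t\|_{L^{40/3}_tL^{20/9}_x}\\
\lesssim M^{1/8}\big(\|n(t_0)\|_2+\|n_t(t_0)\|_{H^{-1}}+\|(\partial_t^2-\Delta)n\|_{L^1_tH^{-1}_x}\big).
\end{multline*}

(5) If $N\geq8$ and $(i\partial_t+\Delta)v=F+F'$ on an interval $I$ with $|I|\leq1/N$, then
\[
\|P_Nv\|_{L^{10/3}_xL^2_t}\lesssim N^{-1/5+}\big(\|v\|_{L^\infty_tL^2_x}+\|F\|_{L^1_tL^2_x}+\|F'\|_{L^{4/3}_xL^2_t}\big).
\]
\end{prop}

\begin{proof}
Part (1) is the endpoint estimate of \cite{KT}, and part (2) is in \cite{KRS}. In part (3), $f$ is an $H^1$ eigenfunction of $-\Delta+V$ by \cite{IS}, and this operator has no positive eigenvalue by \cite{IJ}. Part (4) is the Strichartz estimate for the wave equation on a compact manifold \cite{MSS}, interpolated between the exponents $(10/3,10/3)$ and $(\infty,2)$.

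Part (5) follows from spectral cluster bounds, in the manner of the square function estimates of \cite{MSS}. Let $\Pi_j$ be the projection onto $jN\leq|\xi|^2<(j+1)N$. Only indices $j\sim N$ matter, and for these the shell has width $O(1)$. By \cite{So},
\[
\|\Pi_j\|_{L^2\to L^{10/3}}\lesssim N^{3/10},\qquad\|\Pi_j\|_{L^{4/3}\to L^2}\lesssim N^{1/2}.
\]
Let $I=[t_0,t_1]$ and $a=\mathbf{1}_Iv$. Then $(i\partial_t+\Delta+iN)a=\Phi+\Phi'$, where $\Phi'=\mathbf{1}_IF'$ and
\[
\Phi=\mathbf{1}_I(F+iNv)+i\delta_{t_0}v(t_0)-i\delta_{t_1}v(t_1).
\]
Here $\Phi$ is an $L^2_x$-valued measure in time, with total mass $m\lesssim\|v\|_{L^\infty_tL^2_x}+\|F\|_{L^1_tL^2_x}$. Take the Fourier transform in time, with kernel $e^{i\tau t}$. If $\alpha_j$ is the total mass of $\Pi_j\Phi$, then $\|\alpha\|_{\ell^2}\leq m$, and
\[
\|P_N\widehat a(\tau)\|_{10/3}\lesssim N^{3/10}\sum_{j\sim N}\frac{\alpha_j+N^{1/2}\|\widehat{\Phi'}(\tau)\|_{4/3}}{N+|\tau-jN|}.
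\]
We take the $L^2_\tau$ norm. By Young's inequality, the terms with $\alpha_j$ contribute $N^{3/10-1/2+}m$. The others contribute $N^{-1/5}\log N\,\|\widehat{\Phi'}\|_{L^2_\tau L^{4/3}_x}$. Minkowski's inequality and Plancherel's theorem, applied on each side, give the result.
\end{proof}

\subsection{A uniform resolvent lemma}

The potential $n$ is large and scaling-critical, and may concentrate at several scales. We therefore need estimates which depend only on its size. Uniform Strichartz estimates below the ground state are the central tool of \cite{GN,CHN}, where the potential is a free wave. We need only static potentials, but with a condition on the negative part alone, and with an additional $L^q$ bound.

\begin{prop}\label{unif}
Let $V$ be a real function on $\R^4$ with $\|V\|_2\leq E$ and $\|V_-\|_2\leq b<S$. Suppose that either $q=4$ and $z\notin\R$, or $4\leq q<\infty$ and $z<0$. Then
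\[
\|f\|_q\lesssim_{E,b,q}\|f+\cR(z)Vf\|_q\qquad\text{for all }f\in L^q .
\]
\end{prop}

\begin{proof}
Let $1/p=1/2+1/q$, so that $4/3\leq p<2$.

\smallskip\noindent\underline{Step 1: a refined bound for $\cR(z)$.} For every $M\in2^{\mathbb{Z}}$ we have
\[
\|P_M\cR(z)h\|_{10/3}\lesssim M^{4/q-6/5}\|P_Mh\|_p .
\]
Indeed, if $z<0$ or $M\not\sim|z|^{1/2}$, then $\cR(z)$ acts at frequency $M$ by a kernel with $L^1$ norm $O(M^{-2})$, and we apply Bernstein's inequality. In the remaining case $q=4$, and we combine Bernstein's inequality with Proposition \ref{linear}(2). Since $L^p\subset\dot B^0_{p,2}$, it follows that $\cR(z)$ maps $L^p$ to $\dot B^{6/5-4/q}_{10/3,10/3}$, uniformly in $z$. The refined Sobolev inequality \cite[Theorem 2.42]{BCD} now gives, with $\vartheta=10/(3q)<1$,
\begin{equation}\label{refined}
\|\cR(z)h\|_q\lesssim\|h\|_p^{\vartheta}\Big(\sup_MM^{-4/q}\|P_M\cR(z)h\|_\infty\Big)^{1-\vartheta}.
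\end{equation}
In particular, $\cR(z):L^p\to L^q$ is uniformly bounded.

\smallskip\noindent\underline{Step 2: extraction of a limit.} Suppose that the proposition fails in one of its two cases. Then there are $V_k,z_k,f_k$ with $\|f_k\|_q=1$ and $\|f_k-g_k\|_q\to0$, where
\[
g_k=\cR(z_k)h_k,\qquad h_k=-V_kf_k .
\]
The $h_k$ are bounded in $L^p$. The problem is invariant under translations, and under the dilations $(V,z)\mapsto(\lambda^2V(\lambda\,\cdot),\lambda^2z)$. By \eqref{refined}, we may thus assume $|P_1g_k(0)|\geq c>0$. This forces $z_k$ to be bounded, since $\|P_1g_k\|_\infty\lesssim|z_k|^{-1}$ for large $|z_k|$.

After passing to a subsequence, $z_k\to z$ and $\operatorname{Im}z_k$ has a constant sign. Also $V_k\rightharpoonup V$ in $L^2$, and $f_k,g_k\rightharpoonup f\neq0$ in $L^q$. By convexity, $\|V_-\|_2\leq b$. Since $\Delta g_k$ is bounded in $L^p_{\rm loc}$, both $g_k$ and $f_k$ converge strongly in $L^2_{\rm loc}$. Hence $h_k\rightharpoonup-Vf$ in $L^p$.

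The kernel of $\cR(z_k)$ is $O(|x|^{-2}+|x|^{-3/2})$, and it is $O(|x|^{-2})$ if $z_k<0$. By dominated convergence, $\cR(z_k)\varphi$ converges strongly in $L^{p'}$ for each test function $\varphi$. We conclude that
\[
f=-\cR(z)Vf,
\]
where $\cR(z)$ stands for a boundary value if $z\geq0$.

\smallskip\noindent\underline{Step 3: the limit vanishes.} If $z>0$, then $q=4$ and Proposition \ref{linear}(3) gives a contradiction. Otherwise, write $V=V'+V''$, where $V'$ is small in $L^2$ and $V''$ is bounded with compact support. Then
\[
(1+\cR(z)V')f=-\cR(z)V''f\in L^4\cap L^q .
\]
The Neumann series converges in both spaces, so $f\in L^4$. Thus $Vf\in L^{4/3}\subset\dot H^{-1}$. It follows that $f\in\dot H^1$, and that $f\in L^2$ unless $z=0$. Pairing the equation with $f$, we get
\[
z\|f\|_2^2=\|\nabla f\|_2^2+\int V|f|^2\geq(1-b/S)\|\nabla f\|_2^2>0,
\]
where the left side is read as $0$ if $z=0$. This contradicts $z\notin(0,\infty)$.
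\end{proof}

We now transfer this to the torus. For admissible $n$, let
\[
H=-\Delta+n,\qquad Q_N=N^2(H+N^2)^{-1}.
\]
The operator $Q_N$ is a low-frequency cutoff adapted to $H$.

\begin{prop}\label{torus}
Fix $4\leq q<\infty$. There is a dyadic number $N_0\geq8$ such that the following hold for all $N\geq N_0$ and all admissible $n$.

(1) If $f=(H+N^2)^{-1}g$, then $\|f\|_{H^1}+N\|f\|_2\lesssim\min(\|g\|_{H^{-1}},N^{-1}\|g\|_2)$.

(2) $\|Q_N\|_{L^4\to L^q}\lesssim N^{1-4/q}$, and $Q_N$ is uniformly bounded on $L^4$ and on $L^{4/3}$.

(3) If $n(t)$ is admissible for $t\in I$ and $\|n_t\|_{L^1_tL^2_x(I)}\lesssim1$, then, on $I$,
\[
\|v\|_{L^2_tL^4_x}\lesssim\|v\|_{L^\infty_tL^2_x}+\|v\|_{L^1_tH^1_x}+\|(i\partial_t-H)v\|_{L^1_tL^2_x+L^2_tL^{4/3}_x}
\]
for all smooth $v$.
\end{prop}

\begin{proof}
(1) By \eqref{ims}, $\int n_-|f|^2\leq(b/S)(\|\nabla f\|_2^2+C\|f\|_2^2)$. So for large $N$ we have $\langle(H+N^2)f,f\rangle\gtrsim\|f\|_{H^1}^2+N^2\|f\|_2^2$, and the claim follows.

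(2) Let $f=(H+N^2)^{-1}g$. We regard $\chi_jf$ and $V=\mathbf{1}_{B_j}n$ as functions on $\R^4$. Then
\[
(-\Delta+V+N^2)(\chi_jf)=\chi_jg-2\operatorname{div}(f\nabla\chi_j)+f\Delta\chi_j .
\]
Proposition \ref{unif} with $z=-N^2$ and Young's inequality give
\[
\|\chi_jf\|_q\lesssim N^{-1-4/q}\|g\|_4+N^{-1}\|f\|_q .
\]
Sum over $j$ and absorb the last term. The bound on $L^4$ is the case $q=4$, and the bound on $L^{4/3}$ follows by duality.

(3) We first use Kato's smoothing argument, as in \cite{RS}. Let $V$ be a bounded function as in Proposition \ref{unif}. Let $w$ solve $(i\partial_t+\Delta-V)w=F$ on $[t_0,\infty)\times\R^4$, with $w(t_0)\in L^2$. Let $w_0$ solve the same problem with $V=0$. For $\operatorname{Im}z>0$, put $\widehat w(z)=\int_{t_0}^\infty e^{iz(t-t_0)}w\dd t$. Then
\[
(1+\cR(z)V)(\widehat w-\widehat w_0)=-\cR(z)V\widehat w_0 .
\]
By Propositions \ref{unif} and \ref{linear}(2), and H\"older's inequality,
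\[
\big\||V|^{1/2}(\widehat w-\widehat w_0)\big\|_2\lesssim\|\widehat w-\widehat w_0\|_4\lesssim\|V\widehat w_0\|_{4/3}\lesssim\big\||V|^{1/2}\widehat w_0\big\|_2 .
\]
Apply Plancherel's theorem in $\operatorname{Re}z$ and let $\operatorname{Im}z\to0$. This gives
\[
\|Vw\|_{L^2_tL^{4/3}_x}\lesssim\big\||V|^{1/2}w\big\|_{L^2_{t,x}}\lesssim\|w_0\|_{L^2_tL^4_x}.
\]
Using Proposition \ref{linear}(1) for $w_0$ and then for $w$, we obtain
\begin{equation}\label{static}
\|w\|_{L^2_tL^4_x}\lesssim\|w(t_0)\|_2+\|F\|_{L^1_tL^2_x+L^2_tL^{4/3}_x}.
\end{equation}

Now split $I$ into $O(1)$ intervals $[t_0,t_1]$ on which $\|n(t)-n(t_0)\|_2$ is smaller than a small constant. On each of them, apply \eqref{static} with $w=\chi_jv$, $V=\mathbf{1}_{B_j}n(t_0)$, and
\[
F=\chi_j(i\partial_t-H)v+[\Delta,\chi_j]v+(n(t)-n(t_0))\chi_jv,
\]
extended by zero after $t_1$. The second term is bounded in $L^1_tL^2_x$ by $\|v\|_{L^1_tH^1_x}$. The third is placed in $L^2_tL^{4/3}_x$ and absorbed.
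\end{proof}

\section{Local theory}

\begin{prop}[Continuation]\label{local}
Smooth data generate a unique smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\|U(t)\|_{\cH^2}$ is unbounded on $[0,T^*)$.
\end{prop}

\begin{proof}
For each integer $k\geq5$, the system is locally well-posed in $\cH^k$, with a lifespan bounded below in terms of the norm of the data \cite{Ki}. It therefore suffices to show that an $\cH^k$ solution which is bounded in $\cH^2$ on a finite interval is bounded in $\cH^k$ there. Constants in this proof may depend on the $\cH^2$ bound. Let $w=u_t$, so that $iw_t=Hw+n_tu$. We use the Brezis--Gallouet inequality
\[
\|f\|_\infty\lesssim(1+\|f\|_{H^2})\log(e+\|f\|_{H^3}).
\]

Since $n$ is bounded in $L^4$, the form of $H+C$ is equivalent to $\|\cdot\|_{H^1}^2$ for large $C$. Also $\|nu\|_{H^1}\lesssim\|n\|_{H^2}$. Hence
\[
y=e+\langle(H+C)w,w\rangle+\|\nabla n\|_{H^1}^2+\|n_t\|_{H^1}^2\sim1+\|U\|_{\cH^3}^2 .
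\]
Differentiating, we find
\begin{align*}
y'&\lesssim\|n_t\|_2\|w\|_4^2+\|w\|_{H^1}\|n_tu\|_{H^1}+\|n_t\|_{H^1}\big\||u|^2\big\|_{H^3}\\
&\lesssim(1+\|u\|_\infty)\,y\lesssim y\log y .
\end{align*}
So $U$ is bounded in $\cH^3$.

Next suppose that $U$ is bounded in $\cH^{m-1}$, where $4\leq m\leq k$. Let $y=e+\|w\|_{H^{m-2}}+\|n\|_{H^{m-1}}+\|n_t\|_{H^{m-2}}$. Since $\|nu\|_{H^{m-2}}\lesssim1$, we have $y\sim1+\|U\|_{\cH^m}$. The usual product estimates give $\|n_tu\|_{H^{m-2}}+\||u|^2\|_{H^m}\lesssim y$ and
\[
\|nw\|_{H^{m-2}}\lesssim\|n\|_\infty\|w\|_{H^{m-2}}+\|n\|_{W^{m-2,4}}\|w\|_4\lesssim y\log y .
\]
Duhamel's formula and Gr\"onwall's inequality show that $y$ is bounded, and we conclude by induction.
\end{proof}

We turn to the short-time Strichartz estimates. We allow a source term, which will be needed in Section \ref{longsec}.

\begin{prop}[Short-time estimates]\label{short}
Let $K\geq1$ and $|I|\leq1/K$. Let $u,n$ be smooth on $I\times\T^4$, with $n(t)$ admissible, $\|u(t)\|_{H^1}\lesssim1$ and $\|n_t(t)\|_2\lesssim K$. Put $G=(i\partial_t-H)u$.

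(1) For $N\leq K$,
\[
N\|P_Nu\|_{L^2_tL^4_x(I)}\lesssim N^{0+}\big(1+N\|G\|_{L^2_tL^{4/3}_x(I)}\big).
\]

(2) If moreover $G=0$ and $\|u(t)\|_{H^2}+\|n(t)\|_{H^1}\lesssim K$, then for all $N$,
\begin{align}
N\|P_Nu\|_{L^2_tL^4_x(I)}&\lesssim N^{0+}\min(1,K/N)^{1/2},\label{S1}\\
N\|P_Nu\|_{L^{10/3}_xL^2_t(I)}&\lesssim N^{-1/5+}.\label{S2}
\end{align}
\end{prop}

\begin{proof}
Fix a large $q$. The losses in the statement will be at most $N^{4/q}$. By Bernstein's inequality we may assume $N\geq N_0$. We treat both parts together, with $N>K$ allowed only in part (2). Let $g=\|G\|_{L^2_tL^{4/3}_x(I)}$.

\smallskip\noindent\underline{Step 1: the high-energy part of $u$.} Define
\[
v_N=(1-Q_N)u=(H+N^2)^{-1}Hu .
\]
We have $\|Hu\|_{H^{-1}}\lesssim1$, and $\|Hu\|_2\lesssim K$ in part (2). By Proposition \ref{torus}(1),
\[
\|v_N\|_{H^1}+N\|v_N\|_2\lesssim\min(1,K/N).
\]
In particular $\|Q_Nu\|_4\lesssim1$. Since $Q_N$ commutes with $H$ and $\partial_tQ_N=-(H+N^2)^{-1}n_tQ_N$,
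\[
(i\partial_t-H)v_N=F_N+(1-Q_N)G,\qquad F_N=i(H+N^2)^{-1}(n_tQ_Nu).
\]
Proposition \ref{torus}(1) gives $\|F_N\|_2\lesssim N^{-1}\|n_tQ_Nu\|_{4/3}\lesssim K/N$.

Let $\mu_N=N^{-1}\min(1,K/N)$. On any $I'\subset I$ with $|I'|\leq1/N$, we have shown that
\begin{equation}\label{vN1}
\|v_N\|_{L^\infty_tL^2_x}+\|v_N\|_{L^1_tH^1_x}+\|F_N\|_{L^1_tL^2_x}\lesssim\mu_N .
\end{equation}
By parts (2) and (3) of Proposition \ref{torus}, it follows that
\begin{equation}\label{vN2}
\|v_N\|_{L^2_tL^4_x(I')}\lesssim\mu_N+g .
\end{equation}
Since $I$ is covered by $O(1+N/K)$ such intervals,
\begin{equation}\label{vN3}
\|v_N\|_{L^2_tL^4_x(I)}\lesssim N^{-1}\min(1,K/N)^{1/2}+g .
\end{equation}

\smallskip\noindent\underline{Step 2: the low-energy part of $u$.} The resolvent identity gives $Q_{2M}-Q_M=\frac34Q_{2M}(1-Q_M)$, so that
\[
Q_Nu=Q_{N_0}u+\tfrac34\sum_{N_0\leq M<N}Q_{2M}v_M .
\]
By Proposition \ref{torus}(2) and \eqref{vN3},
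\begin{equation}\label{QN}
\|Q_Nu\|_{L^2_tL^q_x(I)}\lesssim1+\sum_{M<N}M^{1-4/q}(M^{-1}+g)\lesssim1+Ng .
\end{equation}

\smallskip\noindent\underline{Step 3: return to the Littlewood--Paley pieces.} From $HQ_Nu=N^2v_N$ we get
\begin{equation}\label{split}
P_Nu=(1-N^2\Delta^{-1})P_Nv_N+\beta_N,\qquad\beta_N=\Delta^{-1}P_N(nQ_Nu).
\end{equation}
At frequency $N$, the multiplier $1-N^2\Delta^{-1}$ has a kernel bounded in $L^1$. By H\"older's and Bernstein's inequalities, for $s\in\{10/3,4\}$,
\[
\|\beta_N\|_s\lesssim N^{4/q-4/s}\|n\|_2\|Q_Nu\|_q,\qquad
\|\beta_N\|_4\lesssim N^{4/q-2}\|n\|_4\|Q_Nu\|_q .
\]
In part (2) we have $\|n\|_4\lesssim K$. Together with \eqref{vN3} and \eqref{QN}, these bounds prove part (1) and \eqref{S1}. They also show that $\beta_N$ satisfies \eqref{S2}.

It remains to consider the first term of \eqref{split} in \eqref{S2}. Here $(i\partial_t+\Delta)v_N=F_N+nv_N$. We have
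\[
\|n\|_{L^2_xL^\infty_t(I)}\leq E+\|n_t\|_{L^1_tL^2_x(I)}\lesssim1,
\]
so $\|nv_N\|_{L^{4/3}_xL^2_t(I')}\lesssim\mu_N$ by \eqref{vN2}. Proposition \ref{linear}(5) and \eqref{vN1} then give
\[
\|P_Nv_N\|_{L^{10/3}_xL^2_t(I')}\lesssim N^{-1/5+}\mu_N .
\]
Since $10/3\geq2$, we may sum the squares over the intervals $I'$, and \eqref{S2} follows.
\end{proof}

\section{Long-time estimates}\label{longsec}

In this section and the next, $U$ is a solution as in Theorem \ref{main}(2). We fix $T<T^*$ and put
\[
\Lambda=2+\sup_{0\leq t\leq T}\|U(t)\|_{\cH^2},\qquad\sigma=\frac1{70},\qquad r=\frac{20}9 .
\]
All intervals are contained in $[0,T]$. Proposition \ref{short}(2) applies with $K=\Lambda$. Iterating \eqref{S1} and using Bernstein's inequality, we get for any interval $J$
\begin{equation}\label{iter}
\|\nabla u\|_{L^2_tL^4_x(J)}+\|u\|_{L^2_tL^\infty_x(J)}\lesssim\Lambda^{0+}(1+\Lambda|J|)^{1/2}.
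\end{equation}

\begin{prop}\label{long}
(1) If $N\leq\Lambda$ and $|J|\leq N^{-2/3}\Lambda^{-1/3}$, then
\[
N\|P_Nu\|_{L^2_tL^4_x(J)}\lesssim\Lambda^{0+}.
\]

(2) Let $\Lambda^{-1}\leq|J|\leq\Lambda^{-1/2}$, and divide $J$ into intervals $I$ with $(2\Lambda)^{-1}\leq|I|\leq\Lambda^{-1}$. Then, for $M\leq\Lambda^{1+\sigma}$,
\[
\sum_I\Big(\|P_Mn\|_{L^r_xL^\infty_t(I)}+M^{-1}\|P_Mn_t\|_{L^r_xL^\infty_t(I)}\Big)\lesssim\Lambda^{\frac{43}{80}+\sigma+}M^{\frac18}.
\]
\end{prop}

\begin{rem}
Take $|J|=\Lambda^{-1/2}$ and $M\sim\Lambda$. Bernstein's inequality on each $I$ would give $\Lambda^{7/10}$ in part (2). The proposition improves this by $\Lambda^{-3/80+\sigma+}$. Likewise, part (1) improves on the iteration of \eqref{S1} by $(N/\Lambda)^{1/3}$.
\end{rem}

\begin{proof}
(1) Let $K=N^{2/3}\Lambda^{1/3}$, so that $N\leq K\leq\Lambda$ and $|J|\leq1/K$. Put
\[
\tilde u=e^{\Delta/K^2}u,\qquad\tilde n=e^{\Delta/K^2}n .
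\]
Then $\tilde n$ is admissible and $\|\tilde u\|_{H^1}\lesssim1$. The point of this smoothing is that the potential now varies more slowly:
\[
\|\tilde n_t\|_2\lesssim K\|n_t\|_{H^{-1}}\lesssim K .
\]
The error $G=(i\partial_t+\Delta-\tilde n)\tilde u$ is a commutator as in \cite{CET}. If $\phi$ is the Gaussian kernel of $e^{\Delta/K^2}$ on $\R^4$, then
\[
G(x)=\iint\phi(y)\phi(y')\,n(x-y)\big(u(x-y)-u(x-y')\big)\dd y\dd y' .
\]
Thus $\|G\|_{4/3}\lesssim K^{-1}\|n\|_2\|\nabla u\|_4$. By \eqref{iter} and the choice of $K$,
\[
N\|G\|_{L^2_tL^{4/3}_x(J)}\lesssim NK^{-1}(\Lambda/K)^{1/2}\Lambda^{0+}=\Lambda^{0+}.
\]
Proposition \ref{short}(1) therefore gives the desired bound for $P_N\tilde u$. Since $N\leq K$, we have $\|P_Nu\|_4\lesssim\|P_N\tilde u\|_4$, and part (1) follows.

(2) By \eqref{iter}, the source term in the wave equation satisfies
\begin{equation}\label{source}
\big\|\nabla|u|^2\big\|_{L^1_tL^2_x(J)}\lesssim|J|^{1/2}\|u\|_{L^\infty_tL^4_x}\|\nabla u\|_{L^2_tL^4_x(J)}\lesssim\Lambda^{0+}.
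\end{equation}
Proposition \ref{linear}(4) and H\"older's inequality in time then give
\begin{equation}\label{wave}
\|P_Mn\|_{L^1_tL^r_x(J)}+M^{-1}\|P_Mn_t\|_{L^1_tL^r_x(J)}\lesssim\Lambda^{-\frac{37}{80}+}M^{\frac18}.
\end{equation}
For any smooth $f$, the fundamental theorem of calculus gives
\[
\sum_I\|f\|_{L^r_xL^\infty_t(I)}\lesssim\Lambda\|f\|_{L^1_tL^r_x(J)}+\|f_t\|_{L^1_tL^r_x(J)}.
\]
We apply this to $P_Mn$ and to $M^{-1}P_Mn_t$, and use $n_{tt}=\Delta n+\Delta|u|^2$. The terms linear in $n$ are bounded by $\Lambda+M\lesssim\Lambda^{1+\sigma}$ times \eqref{wave}, as required. By Bernstein's inequality and \eqref{source}, the remaining term satisfies
\[
M^{-1}\big\|P_M\Delta|u|^2\big\|_{L^1_tL^r_x(J)}\lesssim M^{1/5}\Lambda^{0+},
\]
which is smaller.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{data}}

Recall the modified energy $\cE$ from \eqref{mod}. Since $\|nu\|_2\leq\|n\|_4\|u\|_4\lesssim\|n\|_{H^1}$, we have
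\begin{equation}\label{equiv}
1+\cE\sim1+\|U\|_{\cH^2}^2 .
\end{equation}

\begin{prop}\label{incre}
If $J=[t_0,t_1]$ has length at most $\Lambda^{-1/2}$, then
\[
|\cE(t_1)-\cE(t_0)|\lesssim\Lambda^{\frac32-\frac1{150}}.
\]
\end{prop}

\begin{proof}
\underline{Step 1: the energy identity.} Since $u_t=-iHu$ and $H$ is self-adjoint,
\[
\frac{\mathrm{d}}{\mathrm{d}t}\|Hu\|_2^2=2\operatorname{Re}\langle n_tu,Hu\rangle=2\int n_t\big(n|u|^2-\operatorname{Re}(\overline u\Delta u)\big)\dd x .
\]
The wave equation gives
\[
\frac{\mathrm{d}}{\mathrm{d}t}\big(\|n_t\|_2^2+\|\nabla n\|_2^2\big)=2\int n_t\Delta|u|^2\dd x=4\int n_t\big(|\nabla u|^2+\operatorname{Re}(\overline u\Delta u)\big)\dd x .
\]
This proves \eqref{identity}.

If $|J|\leq\Lambda^{-1}$, then \eqref{identity} and \eqref{iter} bound the increment by $\Lambda^{1+}$. Otherwise, we divide $J$ into $O(\Lambda^{1/2})$ intervals $I$ as in Proposition \ref{long}(2).

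\smallskip\noindent\underline{Step 2: the term $n_t|\nabla u|^2$.} Let $X_M=\int_J\int P_Mn_t\,|\nabla u|^2\dd x\dd t$. With the convention that $P_{\leq M/16}=0$ for $M<16$, the function $|\nabla P_{\leq M/16}u|^2$ is orthogonal to $P_Mn_t$. Hence
\[
|X_M|\leq\int_J\int|P_Mn_t|\,|\nabla P_{>M/16}u|\,\big(|\nabla u|+|\nabla P_{\leq M/16}u|\big)\dd x\dd t .
\]
By \eqref{iter}, the last factor is $O(\Lambda^{0+})$ in $L^2_tL^4_x(I)$, and therefore also in $L^4_xL^2_t(I)$.

Suppose first that $M\leq\Lambda^{1+\sigma}$. We use H\"older's inequality with $\frac1r+\frac3{10}+\frac14=1$, followed by \eqref{S2} and Proposition \ref{long}(2). This gives
\begin{align*}
|X_M|&\lesssim\Lambda^{0+}\sum_I\|P_Mn_t\|_{L^r_xL^\infty_t(I)}\|\nabla P_{>M/16}u\|_{L^{10/3}_xL^2_t(I)}\\
&\lesssim\Lambda^{\frac{43}{80}+\sigma+}M^{1+\frac18-\frac15}=\Lambda^{\frac{43}{80}+\sigma+}M^{\frac{37}{40}}.
\end{align*}
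The sum over these $M$ is $O(\Lambda^{\frac32-\frac3{80}+2\sigma+})=O(\Lambda^{\frac32-\frac1{112}+})$.

For $M>\Lambda^{1+\sigma}$, we use instead $\|n_t\|_2\lesssim\Lambda$ and \eqref{S1}, and find
\[
|X_M|\lesssim\Lambda^{\frac32+}M^{0+}(\Lambda/M)^{1/2}.
\]
The sum over these $M$ is $O(\Lambda^{\frac32-\frac\sigma2+})$.

\smallskip\noindent\underline{Step 3: the term $n_tn|u|^2$.} Choose a dyadic $N_1\sim\Lambda^{1-\sigma}$ with $N_1\leq\Lambda$, and write $u=P_{\leq N_1}u+P_{>N_1}u$.

We can cover $J$ by $O(\Lambda^{\frac12-\frac{2\sigma}3})$ intervals of length at most $N_1^{-2/3}\Lambda^{-1/3}$. On each of them, Proposition \ref{long}(1) applies to every $N\leq N_1$. Since $\|P_Nu\|_\infty\lesssim N\|P_Nu\|_4$, we obtain
\[
\int_J\int|n_t||n||P_{\leq N_1}u|^2\dd x\dd t\lesssim\Lambda\|P_{\leq N_1}u\|_{L^2_tL^\infty_x(J)}^2\lesssim\Lambda^{\frac32-\frac{2\sigma}3+}.
\]

For the high frequencies, \eqref{S1} and Bernstein's inequality give
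\[
\|P_{>N_1}u\|_{L^2_tL^{40}_x(I)}^2\lesssim N_1^{-\frac15+}.
\]
To estimate $n$, we use Proposition \ref{long}(2) for $M\leq\Lambda^{1+\sigma}$, and the bound $\|P_Mn\|_r\lesssim M^{-4/5}\Lambda$ for larger $M$. This yields
\[
\sum_I\|n\|_{L^\infty_tL^r_x(I)}\lesssim\Lambda^{\frac7{10}-\frac3{80}+\frac{9\sigma}8+}+\Lambda^{\frac7{10}-\frac{4\sigma}5}\lesssim\Lambda^{\frac7{10}-\frac{4\sigma}5}.
\]
By H\"older's inequality with $\frac12+\frac1r+\frac2{40}=1$,
\[
\int_J\int|n_t||n||P_{>N_1}u|^2\dd x\dd t\lesssim\Lambda\cdot\Lambda^{\frac7{10}-\frac{4\sigma}5}\cdot\Lambda^{-\frac{1-\sigma}5+}=\Lambda^{\frac32-\frac{3\sigma}5+}.
\]
The smallest gain in Steps 2 and 3 is $\sigma/2=1/140$, which exceeds $1/150$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Divide $[0,T]$ into at most $1+T\Lambda^{1/2}$ intervals of length at most $\Lambda^{-1/2}$. By Proposition \ref{incre}, \eqref{equiv} and the definition of $\Lambda$,
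\[
\Lambda^2\lesssim1+A^2+(1+T)\Lambda^{2-\frac1{150}}.
\]
Hence $\Lambda\lesssim A+(1+T)^{150}$ for every $T<T^*$. This is \eqref{growth}, and Proposition \ref{local} shows that $T^*=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{data}]
We verify the hypotheses of Theorem \ref{main}. Let $m=\|u_0\|_2$, and note that $n_t$ has mean zero for all times.

(1) On $\T^3$ we have $|\int n|u|^2|\leq\frac14\|n\|_2^2+Cm\|u\|_{H^1}^3$. The conservation laws give
\[
\|U(t)\|_{\cH^1}^2\leq C(R)+Cm\|U(t)\|_{\cH^1}^3 .
\]
If $m$ is small in terms of $R$, a continuity argument bounds $\|U(t)\|_{\cH^1}$ on $[0,T^*)$.

(2) Let $D=\|\nabla u\|_2^2+c_*m^2$. Then $|\int n|u|^2|\leq\|n\|_2D/S$, so that
\[
\Big(1-\frac{\|n\|_2}S\Big)D+\frac12\|n\|_2^2+\frac12\|n_t\|_{\dot H^{-1}}^2\leq\mathsf{E}[U(0)]+c_*m^2 .
\]
Choose $b<S$ such that the right side is at most $b^2/2$. As long as $\|n(t)\|_2<S$, we get $\|n(t)\|_2\leq b$. By continuity, this holds on all of $[0,T^*)$. The same inequality then bounds $\|U(t)\|_{\cH^1}$.

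Negative times follow from the symmetry $(u,n)(t)\mapsto(\overline u,n)(-t)$.
\end{proof}

\end{document}
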